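\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\adj}{\mathrm{adj}}
\newcommand{\Lef}{\operatorname{Lef}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\begin{center}
{\Large\bf The Kauffman polynomial as a Lefschetz number\\[1mm] on Khovanov--Rozansky homology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We lift Rudolph's mod $2$ relation between the Kauffman and Homfly polynomials to the integers. The adjoint $sl_N$ homology of a link carries an involution whose Lefschetz number is the Kauffman polynomial. As a consequence we prove Tripp's conjecture on the canonical genus of Whitehead doubles for all prime alternating knots.
\end{abstract}

\section{Introduction}

Rudolph \cite{Rudolph} found that the Kauffman polynomial of a link can be recovered mod $2$ from its adjoint Homfly polynomial. Morton and Ryder \cite{MR} carried this over to all Kauffman satellite invariants, and asked for an explanation in terms of representation theory. Neither result reaches the Kauffman polynomial with integer coefficients.

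We show here that Rudolph's relation is the congruence between the dimension of a vector space and the trace of an involution on it. The space is the Khovanov--Rozansky homology of the link in the adjoint representation, and the involution lifts the transposition of matrices. Its trace is the Kauffman polynomial itself. The even coefficients, which disappear mod $2$, are what we need to settle Tripp's conjecture for prime alternating knots.

\subsection{The Homfly and Kauffman polynomials}

Our conventions are those of \cite{MR}. Put $z=s-s^{-1}$. The framed Homfly polynomial $P$ and the Kauffman polynomial $D$ satisfy the respective skein relations
\[X_+-X_-=zX_0,\qquad X_+-X_-=z(X_0-X_\infty).\]
In both cases a positive curl gives a factor $v^{-1}$, and the empty link has value $1$. For a knot $K$ we can write
\begin{equation}\label{F}
zD(K)=(v^{-1}-v+z)F_K,\qquad F_K\in\Z[v^{\pm1},z].
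\end{equation}

The \emph{reverse parallel} $L^\pm$ of a framed unoriented link $L$ is given by replacing each component with the two oppositely oriented edges of its framing band. The \emph{adjoint Homfly polynomial} is the sum over sublinks
\[P_\adj(L)=\sum_{M\subset L}(-1)^{|L|-|M|}P(M^\pm),\]
where $|L|$ is the number of components.

\subsection{Adjoint homology}

Fix $N\ge4$. Inserting a projector in each band of $L^\pm$ and taking $sl_N$ homology \cite{KR} gives the \emph{adjoint homology} $H_\adj(L)=\bigoplus H^{i,j}$, which we recall in Section \ref{projector}. It is a bigraded complex vector space, finite dimensional in each $q$-degree $j$. An endomorphism $\tau$ which preserves both degrees has the \emph{Lefschetz number}
\[\Lef(\tau)=\sum_{i,j}(-1)^iq^j\operatorname{tr}(\tau|H^{i,j}).\]
The Lefschetz number of the identity is $P_\adj(L)$, evaluated at $v=q^{-N}$, $s=q$.

\subsection{Rudolph's relation and its lift}

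Rudolph's relation states that $P_\adj(L)\equiv D(L)|_{v\to v^2,\,s\to s^2}$ mod $2$. The integer version needs one change of sign.

\begin{theorem}\label{Main}
For each framed link $L$ and each $N\ge4$ there is a degree-preserving involution $\tau$ of $H_\adj(L)$ with
\[\Lef(\tau)=D(L)|_{v=q^{-2N},\ s=-q^2}.\]
The pair $(H_\adj(L),\tau)$ is an invariant of $L$ up to isomorphism.
\end{theorem}

These evaluations, for large $N$, determine the two-variable polynomial $D(L)$. Since $\Lef(\tau)\equiv\Lef(1)$ mod $2$ we recover Rudolph's relation. We also get an inequality: the coefficient of $q^j$ in Theorem \ref{Main} has absolute value at most $\sum_i\dim H^{i,j}$.

The theorem applies to every satellite of $L$, so it expresses each Kauffman satellite invariant as a linear combination of Lefschetz numbers. We do not construct separate involutions for the higher colours $R_\lambda$ of \cite{MR}.

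The closest earlier result is due to Bodish, Elias and Rose \cite{BER}. Following Lusztig's principle of folding \cite{Lusztig}, they put an involution on $\Lambda^n$-coloured $sl_{2n}$ homology and relate its trace to the spin invariant of $so_{2n+1}$. Their colour depends on the rank. The adjoint colour is available in all ranks, and so it can see a two-variable polynomial.

\subsection{Whitehead doubles}

The \emph{canonical genus} $g_c$ of a knot is the least genus of a surface given by applying Seifert's algorithm to one of its diagrams. Tripp \cite{Tripp} conjectured that the canonical genus of a Whitehead double of $K$ is the crossing number $c(K)$, and proved this for the $(2,n)$ torus knots. The conjecture has since been studied mainly for prime alternating knots. It was proved for $2$-bridge knots by Nakamura \cite{Nakamura}, for algebraic alternating knots by Gruber \cite{Gruber}, and for further families in \cite{BJ,JL}.

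\begin{theorem}\label{Double}
Let $W$ be a Whitehead double of a non-trivial knot $K$, with either clasp and any number of twists. Then
\[\deg_zF_K+1\le g_c(W)\le c(K).\]
In particular $g_c(W)=c(K)$ for every prime alternating knot $K$.
\end{theorem}

Gruber's proof uses Rudolph's relation, and so needs the leading coefficient of $F_K$ to survive mod $2$. Theorem \ref{Main} removes this restriction. The earlier proofs also show that the Homfly polynomial of $W$ detects $g_c(W)$. Ours uses homology, and makes no such claim for the polynomial.

\subsection{The strategy for a proof of Theorem \ref{Main}}

For large $N$ the invariant multilinear forms on $sl_N$ have a basis of products of traces, indexed by the permutations without fixed points. Transposing the matrices inverts the permutation. The basis elements left fixed are then the perfect matchings, which also index a basis of the Kauffman skein of the disc. For four matrices there are nine basis elements, and three are fixed.

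We lift transposition to complexes by reversing all orientations and turning each band over. A trace sees only the summands which this operation fixes, and the complex of a doubled crossing has at most three of them. This forces a linear relation between the two crossings and the two smoothings. Its coefficients can then be found from the homology of the unknot.

\section{Matrix factorisations}

\subsection{Khovanov--Rozansky complexes}

By a \emph{graph} we mean an oriented tangle diagram in a disc in which every crossing has been flattened to a vertex. These vertices are the wide edges of \cite{KR}. Each edge carries a variable of degree $2$.

Khovanov and Rozansky assign to a graph a graded matrix factorisation of $\sum\pm x_i^{N+1}$, where the sum runs over the endpoints and the signs record their orientations. We use the same symbol for the graph and the factorisation. Gluing graphs corresponds to the tensor product over the shared variables.

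We work over $\C$, in the homotopy category of graded factorisations with finite-dimensional cohomology. Idempotents split in this category, and morphisms commute with the boundary variables. When there is no boundary we identify a factorisation with its cohomology. We suppress shifts of the $\Z_2$-grading, or \emph{parity}, and ignore parity when taking traces. Write $q^jM$ for $M$ shifted up by $j$, and put $[n]=(q^n-q^{-n})/(q-q^{-1})$.

The following facts are taken from \cite{KR}; see also \cite{Rasmussen,Wu}. The complexes in (e) agree with those of \cite{KR} up to overall shifts and the choice of mirror image.

\begin{theorem}[Khovanov and Rozansky]\label{KRthm}\
\begin{enumerate}
\item[(a)] The variables at the two ends of an arc act in the same way, with $N$th power zero. A circle gives $A=\C[x]/(x^N)$, with $1$ in degree $1-N$. A vertex carrying a loop is isomorphic to $[N-1]$ copies of an arc. Two vertices joined by a coherently oriented bigon give $[N-2]$ copies of the pair of arcs left by erasing the bigon, together with one copy of the other pair of disjoint arcs.
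\item[(b)] The morphisms of all degrees from $M$ to $M'$ form the cohomology of $M^*\otimes M'$. The dual of a graph with $2k$ endpoints is $q^{k(N-1)}$ times its reflection in the boundary circle, with orientations reversed.
\item[(c)] There are saddle maps of degree $N-1$. Up to non-zero scalars they give the action of $A$ when a circle merges with an arc, and the map $1\mapsto\sum x^iy^{N-1-i}$ when a circle splits.
\item[(d)] There are maps $\chi$ of degree $1$ in each direction between a vertex $B$ and its oriented smoothing $X_0$. Up to sign, both composites are the difference of the variables at two diagonally opposite endpoints.
\item[(e)] Define the complex $C(T)$ of an oriented tangle diagram $T$ by gluing the complexes
\[C(X_+)=(qX_0\xrightarrow{\chi}B),\qquad C(X_-)=(B\xrightarrow{\chi}q^{-1}X_0),\]
with $B$ in homological degree $0$. Its homotopy type is unchanged by the second and third Reidemeister moves. A positive curl shifts it by $q^N$ and one homological step. If $T$ is closed, with $c$ crossings, then $C(T)$ has Euler characteristic $(-1)^cP(T)$ at $v=q^{-N}$, $s=q$, and its parity is that of the number of Seifert circles.
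\end{enumerate}
\end{theorem}

By (d), the variables at the two ends of a strand through a crossing are homotopic. The homotopy is $\pm\chi$, so it commutes with all the variables.

\subsection{Reversing orientations}

For a factorisation $(M,d)$ put $\Theta(M,d)=(M,\sqrt{-1}\,d)$. This functor changes the sign of the potential and commutes with gluing. It does not change the cohomology of a closed factorisation. The parity operator gives a natural isomorphism $\Theta^2\cong1$, which is also compatible with gluing.

An arc and a vertex are the Koszul factorisations belonging to the regular sequences
\[(x_1-x_2)\qquad\mbox{and}\qquad(x_1+x_2-x_3-x_4,\ x_1x_2-x_3x_4),\]
and are determined up to isomorphism by these sequences and the potential. Reversing orientations only changes the signs of the sequences and of the potential. So $\Theta$ takes each graph to its reverse. By Theorem \ref{KRthm}(b) the maps $\chi$ and the saddle span the spaces of morphisms of their degrees, so $\Theta$ preserves them up to non-zero scalars. Hence $\Theta C(T)$ is isomorphic to the complex of the reverse of $T$.

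\subsection{The adjoint projector}\label{projector}

From now on boundary points are grouped in adjacent oppositely oriented pairs, called \emph{ports}. A \emph{turnback} is an arc joining the two points of a port. Let $I$ be a band of two oppositely oriented arcs joining two ports, and let $E$ consist of two turnbacks, with variables $x$ and $x'$. Put $h=\sum x^ix'^{N-1-i}$ and
\[\Pi=\Bigl(\cdots\xrightarrow{h}q^{3N+1}E\xrightarrow{x-x'}q^{3N-1}E\xrightarrow{h}q^{N+1}E\xrightarrow{x-x'}q^{N-1}E\longrightarrow I\Bigr).\]
The last map is the saddle, and $I$ is in homological degree $0$. This is a simple case of the categorified projectors of \cite{CK,Cautis}. Its Euler characteristic is $I-E/[N]$.

All our complexes are built by gluing copies of $\Pi$ to bounded complexes. The closed ones are therefore finite dimensional in each $q$-degree, and zero in very negative $q$-degrees. We write $\Hom$ and $\End$ for degree-preserving chain maps up to homotopy.

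Call a complex \emph{admissible} if it becomes contractible when a turnback is attached at any one port. Write $\widehat Y$ for $Y$ with $\Pi$ attached at every port. The inclusion $I\to\Pi$ gives a map $Y\to\widehat Y$.

\begin{theorem}\label{Pi}
Each complex $\widehat Y$ is admissible. If $Z$ is admissible then the inclusion of $Z$ in the complex given by attaching $\Pi$ at a port is a homotopy equivalence, and restriction gives $\Hom(\widehat Y,Z)\cong\Hom(Y,Z)$. If $Y$ is a single factorisation then $\End(\widehat Y)$ is a quotient of $\End(Y)$.
\end{theorem}

\begin{proof}
Attaching a turnback to $\Pi$ gives a turnback tensored over $A$ with the periodic resolution $\cdots\to A\otimes A\to A\otimes A\to A$. This is contractible as a complex of left $A$-modules, which proves the first statement.

Attach $\Pi$ to $Z$ and divide by the subcomplex $Z$. The quotient has an exhaustive termwise split filtration whose layers are copies of $Z$ with $E$ attached. These are contractible, and hence so is the quotient.

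The terms of $\widehat Y/Y$ are sums of factorisations $M$ containing a turnback. By Theorem \ref{KRthm}(b) the complex of maps from such an $M$ to $Z$ is acyclic. The complex of maps from $\widehat Y/Y$ to $Z$ is then the limit of a surjective tower of acyclic complexes, and so is acyclic. This proves the statement about $\Hom$.

Finally, a single factorisation $Y$ is the top term of $\widehat Y$, so $\End(Y)$ maps onto $\Hom(Y,\widehat Y)$.
\end{proof}

For an unoriented tangle diagram $T$ define $C_\adj(T)$ by inserting at least one copy of $\Pi$ in each band of $C(T^\pm)$. A turnback can be drawn back along a band by second Reidemeister moves until it meets a copy of $\Pi$. The argument above then shows that the number and positions of the copies do not affect the homotopy type. So $C_\adj(T)$ is invariant under regular isotopy. For a link $L$ its homology is $H_\adj(L)$. It lies in a single parity and has Euler characteristic $P_\adj(L)$.

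Next to $\Pi$, a crossing between the two edges of a band can be replaced by a vertex, since its oriented smoothing consists of turnbacks. Two such vertices cancel, by Theorem \ref{KRthm}(a). A positive curl in $T$ gives a full twist in the band and a curl in each edge, so it shifts $C_\adj(T)$ by $q^{2N}$ and two homological steps.

Call $Z$ \emph{rigid} if $\End(Z)$ consists of scalars. When $T$ consists of disjoint arcs, $C_\adj(T)$ is rigid by Theorems \ref{KRthm}(b) and \ref{Pi}. Attaching a doubled crossing is an invertible operation on admissible complexes. Hence $C_\adj(T)$ is also rigid when $T$ is a crossing, or either side of a Reidemeister move.

\section{Symmetries}

\subsection{Symmetries and their squares}

Place all ports along the top and bottom of a rectangle, oriented as $\downarrow\uparrow$, and write $ZZ'$ for $Z$ stacked above $Z'$. Let $b$ be the vertex with a port $\downarrow\uparrow$ at the bottom and a port $\uparrow\downarrow$ at the top. We also write $b$ for any number of copies side by side. For one copy, Theorem \ref{KRthm}(a) gives
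\begin{equation}\label{bb}
\Theta(b)\,b\cong I\oplus[N-2]E.
\end{equation}
It also shows that $b$ takes a turnback to a sum of turnbacks. So attaching $b$ is an invertible operation on admissible complexes.

A \emph{symmetry} of an admissible complex $Z$ is an element
\[f\in\Hom(bZ,\ \Theta(Z)b).\]
It need not be invertible. Pairs $(Z,f)$ can be placed side by side, and they can be stacked using the composite
\begin{equation}\label{stack}
bZZ'\xrightarrow{\ f\ }\Theta(Z)\,b\,Z'\xrightarrow{\ f'\ }\Theta(ZZ')\,b.
\end{equation}
These operations are associative and obey the interchange law, because the tensor product does.

The equivalences $b\Pi\to\widehat b\leftarrow\Theta(\Pi)b$ give a symmetry of $\Pi$. It is compatible with the inclusion $I\to\Pi$, so by Theorem \ref{Pi} it acts as an identity for stacking. When $Z$ is closed, a symmetry is simply an endomorphism of its homology.

Fix an inclusion $I\to\Theta(b)b$ as in (\ref{bb}), and use it at every port. The \emph{square} of $f$ is the element of $\End(Z)$ given by
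\[Z\simeq\Theta(b)\,bZ\xrightarrow{\ f\ }\Theta(bZ)\,b\xrightarrow{\Theta f}\Theta^2(Z)\,\Theta(b)\,b\simeq Z.\]
When pairs are stacked, the identifications at the common ports cancel. So the square of a glued pair is the tensor product of the squares of its pieces. For a closed pair it is the usual square composed with the parity operator.

\begin{theorem}\label{rigid}
Let $Z$ be admissible and rigid. A symmetry of $Z$ is either invertible or has square zero. If one symmetry is invertible then every symmetry is a multiple of it.

When $T$ is a cup, a cap or a crossing, $C_\adj(T)$ has a symmetry with square $1$, which is unique up to sign.
\end{theorem}

\begin{proof}
The complexes $bZ$ and $\Theta(Z)b$ are rigid, being images of $Z$ under equivalences of categories. If the square of $f$ is non-zero then it is invertible. Then $f$ is a split injection of a non-zero complex into a rigid one, and so is invertible. An invertible symmetry identifies the space of symmetries with $\End(bZ)$, which consists of scalars.

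It remains to find an invertible symmetry for each of the tangles listed, since it can then be rescaled. For a cup or a cap this is given by (\ref{bb}). For a crossing, replace the two vertices above it by half twists in the bands. Slide these down through the crossing by Reidemeister moves, and replace them by vertices again. The edges of both bands have been interchanged, so the doubled crossing now has the reverse orientation.
\end{proof}

\subsection{Lefschetz classes}

Consider $\C((q))$-linear combinations of pairs $(Z,f)$ with $m$ ports at the bottom and $n$ at the top. Declare a combination to be zero if its Lefschetz number vanishes whenever it is completed to a closed one by gluing on further pairs. The resulting spaces are the morphisms $m\to n$ of a monoidal category $\mathcal V$.

Write $[Z,f]$ for the class of a pair. It depends only on the isomorphism class of the pair, and is linear in $f$. The class of a closed pair is its Lefschetz number. The next result allows us to calculate classes one summand at a time.

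\begin{theorem}\label{terms}
Let $Z$ be a bounded complex, and write each of its terms as a direct sum of factorisations $q^jY$. For any symmetry $f$ of $\widehat Z$ we have
\[[\widehat Z,f]=\sum(-1)^iq^j[\widehat Y,f_Y],\]
with one term for each summand, where $i$ is its homological degree and $f_Y$ is some symmetry of $\widehat Y$. If $\End(Y)=\C$ and $f_Y$ is not invertible then $[\widehat Y,f_Y]=0$.
\end{theorem}

\begin{proof}
Put $Z_1=bZ$ and $Z_2=\Theta(Z)b$. Moving the projectors past $b$ identifies $f$ with a map $\widehat Z_1\to\widehat Z_2$. By Theorem \ref{Pi} this is determined by a chain map $g:Z_1\to\widehat Z_2$. It is recovered by attaching projectors to $g$ and then applying an equivalence $\Pi\Pi\to\Pi$ at each port.

Filter all these complexes by the subcomplexes $Z^{\ge i}$ of $Z$. Since $\Pi$ lies in non-positive homological degrees, the degree $i$ part of $\widehat Z_2$ involves only $Z^{\ge i}$. Hence $g$ preserves the filtration. The other maps used act only at the ports, so $f$ is represented by a filtered chain map. It induces a symmetry of each layer $\widehat{Z^i}$.

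In any closed completion we now have an endomorphism of a complex which preserves a finite filtration. Its Lefschetz number is the sum of those of the layers. Within a layer only the diagonal blocks for the given direct sum contribute. This gives the formula.

In the last statement $f_Y$ has square zero, by Theorems \ref{Pi} and \ref{rigid}. Every closed completion then has square zero, and so has trace zero.
\end{proof}

\section{The doubled crossing}

\subsection{Its resolutions}

The reverse parallel of a crossing has four crossings, at the corners of a coherently oriented square. Opposite corners have the same sign. For a set $S$ of corners let $\Gamma_S$ be the graph with vertices at the corners in $S$ and oriented smoothings at the others. Then $\Gamma_\emptyset$ consists of a central circle and four arcs, one outside each corner. Write $J$ for these four arcs. They join the four ports in a cycle.

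\begin{theorem}\label{split}
If $|S|=k$ then $\Gamma_S\cong[N-k]J\oplus Y_S$, where $Y_S$ is as follows.
\begin{enumerate}
\item[(a)] If $k\le1$ then $Y_S=0$.
\item[(b)] For two adjacent corners $Y_S$ contains a turnback. The two pairs of opposite corners give the reverse parallels of the two smoothings of the original crossing.
\item[(c)] If $k=3$ or $k=4$ then $\End(Y_S)=\C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (a) and (b) follow from Theorem \ref{KRthm}(a), so take $k\ge3$.

Let $t$ be the variable on the central circle, and let $x_r$ be the variable on the arc at the corner $r$. For $0\le i<N-k$, map $J$ to $\Gamma_\emptyset=J\otimes A$ using $t^i$, and then to $\Gamma_S$ using $\chi$. For $0\le j<N-k$, map back using $\chi$, multiply by $t^j$ and take the coefficient of $t^{N-1}$. The composite is the coefficient of $t^{N-1}$ in
\[\pm t^{i+j}\prod_{r\in S}(t-x_r).\]
This is $0$ when $i+j<N-k-1$ and $\pm1$ when $i+j=N-k-1$. The matrix of composites is therefore invertible, and $[N-k]J$ splits off.

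We find the graded dimension of the endomorphisms of $Y_S$ from Theorem \ref{KRthm}(b). When $k=3$ the arc at the fourth corner gives a factor $q^{N-1}[N]=1+O(q)$, and we omit this arc. Gluing $J$ to its reflection gives $[N]^k$. Gluing $J$ and $\Gamma_S$, in either order, gives $[N][N-1]^k$.

Gluing $\Gamma_S$ to its reflection gives two cycles joined by $k$ bigons. Resolve each bigon by Theorem \ref{KRthm}(a). If all of them are erased there are two circles, while if all but $m\ge1$ are erased there are $m$ circles. The total is
\[([N]+[N-2])^k+([N]^2-1)[N-2]^k.\]
By bilinearity, the graded dimension for $Y_S$ is $q^{k(N-1)}$ times
\begin{multline*}
[2]^k[N-1]^k+[N+1][N-1][N-2]^k\\
-2[N-k][N][N-1]^k+[N-k]^2[N]^k.
\end{multline*}
The first term contributes $1+O(q)$. With $u=q^{2N}$, the other three contribute $q^{2k+2}u^{-1}(1-q^2)^{-k-2}G$, where
\begin{align*}
G={}&(1-q^2u)(1-q^{-2}u)(1-q^{-4}u)^k\\
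&-2(1-q^{-2k}u)(1-u)(1-q^{-2}u)^k+(1-q^{-2k}u)^2(1-u)^k.
\end{align*}
As a polynomial in $u$, $G$ has no constant term. In the coefficient of $u$ the terms $q^{-2k}$ cancel, leaving exponents at least $-4$. For $m\ge2$ the coefficient of $u^m$ has exponents at least $-4k-4(m-2)$. Since $N\ge k\ge3$, only positive powers of $q$ occur in $q^{2k+2}u^{-1}G$. So the endomorphisms of degree $0$ have dimension $1$.
\end{proof}

\subsection{The fixed summands}

\begin{theorem}\label{moved}
Neither $\widehat J$, nor $\widehat Y_S$ with $|S|=3$, has an invertible symmetry.
\end{theorem}

\begin{proof}
Close one of these complexes with an arbitrary oriented tangle. The Euler characteristic is a rational function of $q$, regular at $q=1$. Its value there is a contraction of tensors. Each edge carries $\C^N$, each vertex is $X_0$ minus the interchange of the two factors, and $\Pi$ is the projection of $gl_N$ on $sl_N$.

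The complex thus defines an invariant $4$-linear form on $sl_N$. The closures determine this form, since permutations span the invariant tensors and the pairing between invariants is non-degenerate. Attaching two copies of $b$ leaves the form unchanged, while $\Theta$ transposes its four arguments. An invertible symmetry would therefore make the form invariant under transposition.

The form for $J$ is the trace of a product of the four matrices. For $|S|=3$, expand the three vertices of $\Gamma_S$. The terms with at most one interchange add up to $(N-3)J$. Two adjacent interchanges give a turnback, and hence zero. Two opposite interchanges give a product of two traces of two matrices each, which is invariant under transposition. Three interchanges give minus the trace of a product of all four matrices.

In both cases invariance would imply $\operatorname{tr}(M_1M_2M_3M_4)=\operatorname{tr}(M_4M_3M_2M_1)$ on $sl_N$. This fails for the matrix units $E_{12},E_{23},E_{34},E_{41}$.
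\end{proof}

Choose symmetries with square $1$ as in Theorem \ref{rigid}. Write $\cup$, $\cap$, $\sigma_+$ and $\sigma_-$ for the classes in $\mathcal V$ of the cup, the cap and the two crossings, and put $e=\cup\,\cap$.

\begin{theorem}\label{relation}
There is a relation
\[\alpha\sigma_+-\beta\sigma_-=a+a'e\]
in $\mathcal V$, where $\alpha,\beta\in\C$ are not both zero and $a,a'\in\C q^2+\C q^{-2}$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{terms} to a doubled crossing, using the summands of Theorem \ref{split}. Those containing a turnback become contractible. The copies of $J$, and of $Y_S$ with $|S|=3$, contribute nothing by Theorem \ref{moved}.

When $S$ is a pair of opposite corners the two smoothed crossings have the same sign, so $Y_S$ occurs with a shift $q^{\pm2}$. By Theorem \ref{rigid} these two summands contribute complex multiples of $q^{\pm2}$ and $q^{\pm2}e$.

The summand with $|S|=4$ occurs without a shift, and is the same for both crossings. By Theorems \ref{rigid} and \ref{terms} its two contributions are complex multiples of a single class. Eliminating this class gives the relation.
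\end{proof}

\section{The unknot}\label{unknot}

Write a link diagram in terms of cups, caps and crossings. Gluing the chosen symmetries gives an automorphism $\tau_0$ of its adjoint homology, with $\tau_0^2=\pm1$.

\begin{theorem}\label{swap}
The map $\tau_0$ interchanges the actions of the variables $x$ and $y$ on the two edges of a band.
\end{theorem}

\begin{proof}
Cut the diagram at a level which meets the band, so that $\tau_0$ has the form (\ref{stack}). The first map commutes with the variables just below $b$, and the second with those just above $b$. In the middle complex replace the vertex in this band by a positive crossing. The inclusion is a homotopy equivalence which commutes with all the variables. Now the left variable below the crossing is homotopic to the right variable above it, and conversely.
\end{proof}

\begin{theorem}\label{delta}
Let $\delta=\cap\,\cup$ be the Lefschetz number of $\tau_0$ for the unknot. In degrees at most $0$ it agrees with a non-zero constant multiple of
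\[\frac{q^{2-2N}}{1-q^4}-1.\]
Its coefficients at $q^{2N+2}$ and $q^{2N+4}$ are equal.
\end{theorem}

\begin{proof}
The closure of $\Pi$ is
\[\cdots\longrightarrow q^{3N+1}A\xrightarrow{\ 0\ }q^{3N-1}A\xrightarrow{Nx^{N-1}}q^{N+1}A\xrightarrow{\ 0\ }q^{N-1}A\longrightarrow A\otimes A.\]
The last map is injective. Its image is the ideal generated by the symmetric element $\sum x^iy^{N-1-i}$, which has $q$-degree $0$.

All homology in $q$-degrees at most $0$ lies in the cokernel of this map. The cokernel is generated over $\C[x,y]$ by one element of degree $2-2N$. By Theorem \ref{swap}, $\tau_0$ acts on it as a non-zero multiple of the interchange of $x$ and $y$. The interchange has trace $q^{2-2N}(1+q^4+\cdots+q^{4N-4})$ on $A\otimes A$, and trace $1+O(q)$ on the ideal. This gives the first statement.

The homology in $q$-degree $2N+2$ has basis $x\in q^{3N-1}A$ and $1\in q^{3N+1}A$. Multiplication by $x+y$ acts on these terms as $2x$, and maps this homology isomorphically to that in $q$-degree $2N+4$. It commutes with $\tau_0$, which gives the second statement.
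\end{proof}

\section{The proof of Theorem \ref{Main}}

Two presentations of a framed link by cups, caps and crossings are related by changes in the heights of distant pieces and by the following local moves: straightening a zigzag, turning a crossing through a right angle, the second and third Reidemeister moves, and cancelling two opposite curls.

Changes of height do not alter a pair. The two sides of each local move have isomorphic rigid complexes, carrying symmetries with square $1$. So the two pairs are isomorphic up to the sign of the symmetry. We must now control these signs.

Choose the sign of $\cap$ so that one zigzag equals $1$. Attaching this zigzag to one leg of a cup gives the same diagram as attaching the other zigzag to the other leg. Since $\cup\ne0$ by Theorem \ref{delta}, both zigzags equal $1$. The rotation $\rho$ through a right angle, defined on morphisms $2\to2$ using $\cup$ and $\cap$, then interchanges $1$ and $e$.

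Choose the signs of $\sigma=\sigma_+$ and $\sigma_-$ so that
\[\sigma\,\cup=\lambda\,\cup\quad\mbox{with }\lambda=q^{-2N},\qquad\sigma_-=\sigma^{-1}.\]
We have $\rho(\sigma)=\epsilon\sigma^{-1}$ and $\rho(\sigma^{-1})=\epsilon'\sigma$ for some signs $\epsilon,\epsilon'$.

Apply the relation of Theorem \ref{relation}, and its rotation, to $\cup$. This gives
\begin{equation}\label{two}
\alpha\lambda-\beta\lambda^{-1}=a+a'\delta,\qquad
\alpha\epsilon\lambda^{-1}-\beta\epsilon'\lambda=a'+a\delta.
\end{equation}
Eliminating $\delta$ we get
\[(\alpha a+\beta\epsilon'a')\lambda-(\beta a+\alpha\epsilon a')\lambda^{-1}=a^2-a'^2.\]
The exponents of $q$ in the three terms lie in $\{-2N\pm2\}$, $\{2N\pm2\}$ and $\{0,\pm4\}$. These sets are disjoint, since $N\ge4$, so each term vanishes.

Thus $a'=-\kappa a$ for a sign $\kappa$, and $a\ne0$ by the first equation of (\ref{two}). It follows that $\alpha=\pm\beta$, and we may scale the relation so that $\alpha=1$. Then $\epsilon=\epsilon'=\beta\kappa$. Writing $a=a_1q^{-2}-a_2q^2$, we find from (\ref{two}) that
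\[-\kappa\delta=\frac{q^{2-2N}-\beta q^{2N+2}}{a_1-a_2q^4}-1.\]

Compare this with Theorem \ref{delta}. The lowest degree shows that $a_1\ne0$. The coefficient of $q^{6-2N}$ gives $a_2=a_1$, and the constant term gives $a_1=1$. The coefficients of $q^{2N+2}$ and $q^{2N+4}$ are now $1-\beta$ and $0$, so $\beta=1$. We have shown that
\begin{equation}\label{skein}
\sigma-\sigma^{-1}=(q^{-2}-q^2)(1-\kappa e),\qquad\rho(\sigma^{\pm1})=\kappa\sigma^{\mp1}.
\end{equation}

It remains to find the sign in the third Reidemeister move $\sigma_1\sigma_2\sigma_1=\pm\sigma_2\sigma_1\sigma_2$. By (\ref{skein}) we have $(\sigma-\lambda)(\sigma-q^{-2})(\sigma+q^2)=0$. A minus sign would make $\sigma_2$ conjugate to $-\sigma_1$. This is impossible, because $\lambda$ is an eigenvalue of $\sigma_1$ and $-\lambda$ is not a root of the cubic.

Write $D_N(L)$ for $D(L)$ at $v=q^{-2N}$, $s=-q^2$, so that $z=q^{-2}-q^2$. If $\kappa=1$ then $\Lef(\tau_0)$ is a regular isotopy invariant satisfying the defining relations of $D_N$, and so it equals $D_N(L)$.

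If $\kappa=-1$, replace $\sigma$ by $i\sigma$, where $i=\sqrt{-1}$. This multiplies $\Lef(\tau_0)$ by a power of $i$. The result is a regular isotopy invariant satisfying Kauffman's original relation $X_++X_-=iz(X_0+X_\infty)$, in which a negative curl gives the factor $i\lambda$. By Lickorish's comparison of the two forms of the polynomial \cite{Lickorish}, multiplying this invariant by $(-1)^{|L|}i^w$, where $w$ is the writhe for any orientation, gives $D_N(L)$.

In either case we can multiply $\tau_0$ by a power of $i$ to get a map $\tau$ with
\[\Lef(\tau)=D_N(L),\qquad\tau^2=\pm1.\]
Now $D_N(L)$ is an integer Laurent polynomial in $q$. It is non-zero, since at $q=1$ it is unaffected by crossing changes and takes the value $(1-N)^{|L|}$. If $\tau^2=-1$ then all its traces would be purely imaginary. Hence $\tau^2=1$.

Finally, each move between presentations of $L$ gives an isomorphism of homology which carries one map $\tau$ to a scalar multiple of the other. Their Lefschetz numbers are equal and non-zero, so the scalar is $1$. This completes the proof of Theorem \ref{Main}.

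\section{The proof of Theorem \ref{Double}}

\subsection{Morton's inequality in homology}

Say that a graded space has \emph{spread at most $d$} if each of its $q$-degrees is within $d$ of a multiple of $N$.

Let $T$ be an oriented link diagram, and let $\ell_1,\ldots,\ell_r$ be linear forms in its edge variables. Write $H(T;\ell_1,\ldots,\ell_r)$ for the homology of the Koszul complex given by starting with $C(T)$ and replacing $Z$ by $(qZ\xrightarrow{\ell_i}q^{-1}Z)$ for each $i$ in turn.

A variable in any of the forms can be moved through a crossing. Indeed the homotopy $\pm\chi$ gives a triangular isomorphism between the two Koszul complexes, with the identity on the diagonal. So the homology depends only on the images of the forms in the space with one variable for each component. It is invariant under Reidemeister moves, up to homological shifts and powers of $q^N$.

The next result is the analogue of Morton's bound \cite{Morton} for the $z$-degree of the Homfly polynomial. The proof follows his induction, with the skein exact sequence of \cite{Rasmussen} in place of the skein relation.

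\begin{theorem}\label{spread}
Suppose that $T$ has $c$ crossings and $m$ Seifert circles, and that $\ell_1,\ldots,\ell_r$ span the variables of its components. Then $H(T;\ell_1,\ldots,\ell_r)$ has spread at most $c-m+r$.
\end{theorem}

\begin{proof}
Suppose first that $T$ represents an unlink with $\mu$ components. After a linear change, the forms are the $\mu$ variables and $r-\mu$ zeros. The homology of $qA\xrightarrow{x}q^{-1}A$ lies in degrees $\pm N$, so the spread is at most $r-\mu$. Smoothing a crossing changes the number of components by one, so $m\le c+\mu$. This gives the result.

In general, the identity of $B$ defines a chain map $C(X_-)\to C(X_+)$. Cancelling the two copies of $B$ in its cone leaves
\[qX_0\xrightarrow{\pm(x-y)}q^{-1}X_0,\]
where $x$ and $y$ are the variables on the two arcs. There is then a long exact sequence, preserving $q$-degrees, which relates
\[H(T_-;\ell_1,\ldots,\ell_r),\quad H(T_+;\ell_1,\ldots,\ell_r),\quad H(T_0;\ell_1,\ldots,\ell_r,x-y).\]
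The number $c-m+r$ is the same for all three, and the forms in the third still span. The result follows by induction on $c$, and then on the number of crossing changes needed to reach an unlink.
\end{proof}

\subsection{The lower bound}

Put $g=g_c(W)$. Since $K$ is non-trivial, so is $W$, and $g\ge1$. A diagram realising $g$ has $c-m+1=2g$. By Theorem \ref{spread}, $H(W;x)$ has spread at most $2g$.

Changing a crossing in the clasp of $W$ gives the unknot. Smoothing it gives $K^\pm$, for a suitable framing of $K$. The long exact sequence shows that $H(K^\pm;x,y)$ has spread at most $2g$, where $x$ and $y$ are the variables on the two components.

Define $H_\adj(K;x,y)$ in the same way, starting from $C_\adj(K)$ with one copy of $\Pi$. The term $I$ of $\Pi$ contributes $H(K^\pm;x,y)$. Each other term gives an unknot with two forms, shifted by a power $q^{jN\pm1}$, and so contributes a space of spread at most $2$. Hence $H_\adj(K;x,y)$ has spread at most $2g$.

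We next lift $\tau$ to this Koszul complex, following the proof of Theorem \ref{swap}. The first map in (\ref{stack}) extends to the Koszul complexes for the two variables below $b$. Replace the vertex by a crossing, and move these variables through it by the triangular isomorphisms above. Then transpose the two Koszul factors and apply the second map.

Each step respects the Koszul filtration, and induces an isomorphism on the homology of its layers. On these layers the composite is $\tau$ tensored with the action of a transposition on $\Lambda^k\C^2$, whose traces for $k=0,1,2$ are $1,0,-1$. By Theorem \ref{Main} the resulting endomorphism of $H_\adj(K;x,y)$ has Lefschetz number
\[(q^{-2}-q^2)\Lef(\tau)=\bigl(zD(K)\bigr)\big|_{v=q^{-2N},\ s=-q^2}.\]

Put $n=\deg_zF_K+1$, and take $N>4n$. By (\ref{F}), $zD(K)$ has degree $n$ in $z$. Different powers of $v$ cannot cancel in the evaluation, so it contains a non-zero term $q^{2Nj+2n}$ for some $j$. The homology is non-zero in this degree, which lies at distance $2n$ from the nearest multiple of $N$. Hence $n\le g$.

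\subsection{The upper bound}

This bound is standard, and we include the count. Take a diagram of $K$ with $c=c(K)$ crossings. Its reverse parallel has $4c$ crossings and $2c+2$ Seifert circles, one in each central square and one for each region.

Adjust the framing by twisting one band inside a central square, between the two edges of the other band. Each new crossing adds one Seifert circle. A clasp placed away from the squares adds two crossings and one circle. The resulting diagram of $W$ has $2c-1$ more crossings than circles, so its canonical surface has genus $c$.

Thistlethwaite \cite{Thistlethwaite} proved that $\deg_zF_K=c(K)-1$ for every prime alternating knot. The two bounds then coincide, which completes the proof of Theorem \ref{Double}.

\section*{Acknowledgments}

The idea of reading a non-simply laced invariant as the trace of a diagram automorphism comes from Lusztig \cite{Lusztig}, and its use in link homology from Bodish, Elias and Rose \cite{BER}. The route from Rudolph's relation to Tripp's conjecture is due to Gruber \cite{Gruber}.

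\end{document}
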